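# Semisimple Galois groups over totally real fields with ramification only at $p$

Claude

*Autonomous unpublished manuscript*

*Abstract*

For $p$ odd, we show that every compact $p$-adic Lie group $G$ with semisimple Lie algebra is the Galois group of an extension $L/K$ unramified outside $p$, where $K$ is a number field and $L$ is totally real. If $G$ is a pro-$p$-group, $K$ can be taken of degree $p^2$. If $G$ is a small enough pro-$p$-group, $K$ can be taken cyclic of degree $p$. No isotropy condition is imposed on $G$. The proof solves the relations of a Galois group to a finite order by a choice of tame primes, and then solves them exactly by inverting their Fox matrix.

*Résumé*

Pour $p$ impair, nous montrons que tout groupe de Lie $p$-adique compact $G$ d'algèbre de Lie semi-simple est le groupe de Galois d'une extension totalement réelle d'un corps de nombres $K$, non ramifiée hors de $p$. Si $G$ est un pro-$p$-groupe, on peut prendre $K$ de degré $p^2$ ; si de plus $G$ est assez petit, on peut prendre $K$ cyclique de degré $p$.

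## 1. *Introduction*

Fix an odd prime $p$ and a compact $p$-adic Lie group $G$ with Lie algebra $\mathfrak g$. We ask whether $G$ is the Galois group of an extension $L/K$ unramified outside $p$, with $K$ a number field and $L$ totally real.

Complex places make the corresponding question much easier. If $K$ is $p$-rational with $r_2$ complex places, its maximal pro-$p$-extension unramified outside $p$ has a free Galois group of rank $r_2+1$. Greenberg [Gr] used this fact to construct representations with open image, and Maire [Mai] obtained further representations over $\mathbf Q$ from imaginary fields. For a totally real field the same free group has rank one. More generally, Mazur's theory [Maz] predicts that even representations with semisimple monodromy are rigid, so that one cannot expect to find them by moving in a family.

Two approaches to even representations are available. Boston's description of deformations by generators and relations [Bo] has given two-dimensional examples attached to particular residual fields ([Ra1], [Bö]). Ramakrishna's lifting method ([Ra2], [KLR], [FKP]) is far more general, but it introduces auxiliary primes at which inertia acts unipotently. Such ramification, once non-trivial, survives every finite base change. It is also impossible when $G$ is the group of elements of norm one in a division algebra. We know of no earlier answer to our question that holds for all odd $p$, even for $\mathfrak g=\mathfrak{sl}_2$.

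We answer it for every semisimple $G$ (theorem 8.2.1).

**Theorem** *Assume that $\mathfrak g$ is semisimple. There exist infinitely many number fields $K$ having a totally real Galois extension $L$, unramified outside $p$, with $\mathrm{Gal}(L/K)\cong G$. Moreover:*

*(i) if $G$ is a pro-$p$-group, one can require $[K:\mathbf Q]=p^2$;*

*(ii) if $G$ is a pro-$p$-group acting trivially on $\mathfrak g_0/p^3\mathfrak g_0$ for some $G$-stable lattice $\mathfrak g_0\subset\mathfrak g$, one can require $K/\mathbf Q$ to be cyclic of degree $p$.*

The degrees do not depend on the dimension of $G$. It follows that every reductive Lie algebra over $\mathbf Q_p$ with centre of dimension at most one occurs over a cyclic field of degree $p$, with ramification only at $p$. Leopoldt's conjecture excludes all other reductive Lie algebras over totally real fields (corollary 8.3.1). We also obtain a lifting theorem which requires a cyclic base change of degree $p$ and leaves no auxiliary ramification (theorem 8.1.1). The prime $2$ is not treated.

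The construction has two stages. In sections 4-6 we choose tame primes for which the relations of the Galois group take prescribed values in a given finite group. In section 7 we correct this approximate solution by Newton's method. The resulting representation has inertia of order $p$ at the tame primes. In section 8 we let it take values in a wreath product, so that one base change removes this inertia.

Several ideas are borrowed. The presentation by local relations goes back to Koch [Ko]. Section 5 uses Milnor's reduced group of a link [Mi], and realizes it one prime at a time, in the manner of [Ne] and [KNS]. The use of a large grid of primes, on which terms of highest degree outweigh those that cannot be controlled, is due to Smith [Sm]. Lifting from a high power of $p$ is the principle of [FKP]. Tame ramification is absorbed by a cyclic base change in [Oz] and [HMR]. What has to be added is a bound for the inverse of the Fox matrix which is independent of the number of auxiliary primes, although the diagonal of that matrix is unknown (proposition 7.3.1).

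## 2. *Notations*

For a field $k$, $G_k$ denotes its absolute Galois group. Homomorphisms and cocycles of profinite groups are continuous, and generation is topological. We write $\gamma_j$ for the terms of the lower central series and $\Phi$ for the Frattini subgroup.

Let $k'/k$ be a Galois extension of number fields with group $\Delta$. Until the end of section 7 we assume:

**(H)** *$k'$ is totally real, $k'/k$ is unramified outside $p$, and no completion of $k'$ above $p$ contains $\mu_p$.*

A *$\Delta$-group* is a profinite group endowed with a surjection onto $\Delta$ whose kernel is a pro-$p$-group. Morphisms of $\Delta$-groups commute with these surjections. The simple $\mathbf F_p$-representations of a $\Delta$-group are those of $\Delta$.

Given a $\Delta$-group $F_0$ and pro-$p$-groups $C_1,\dots,C_n$, we map the free profinite product $F_0*C_1*\cdots*C_n$ to $\Delta$, trivially on the $C_i$, and replace the kernel by its maximal pro-$p$-quotient. The resulting $\Delta$-group is written $F_0\sqcup C_1\sqcup\cdots\sqcup C_n$. A morphism from it to a $\Delta$-group, or a $1$-cocycle with values in a pro-$p$ module, may be prescribed independently on the factors.

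A prime of $k$ is *admissible* if it does not divide $p$ and splits completely in $k'(\mu_p)$. For a finite set $S$ of admissible primes we define:

- $G_{k,S}$, the Galois group of the maximal extension of $k$ unramified outside $S$, $p$ and $\infty$;
- $\mathcal G_S$, the Galois group over $k$ of the maximal pro-$p$-extension of $k'$ unramified outside $S$ and $p$.

The group $\mathcal G_S$ is a finitely generated $\Delta$-group.

For $v$ admissible, the maximal pro-$p$-quotient of $G_{k_v}$ is generated by a Frobenius $s$ and a generator $t$ of inertia, with the single relation $sts^{-1}t^{-Nv}=1$. A *local pair* at $v$ is the image of such a pair $(s,t)$, for some choice of a place above $v$.

For a finite $\mathbf F_p[G_k]$-module $A$ we put $A'=\mathrm{Hom}(A,\mu_p)$. We use local duality, the Poitou-Tate theorems and Tate's Euler characteristic formula as in [NSW], chapters VII and VIII.

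## 3. *Strategy*

Let $\Gamma$ be a $\Delta$-group which is a $p$-adic Lie group with semisimple Lie algebra $M$; we allow $M=0$. Put $P=\mathrm{Ker}(\Gamma\to\Delta)$. Suppose that $P$ is generated, as a normal subgroup of $\Gamma$, by elements $\tau_1,\dots,\tau_d$ of order $p$, with $d\ge1$, and that:

**(C)** *for some $\Gamma$-stable lattice $M_0\subset M$, the $\tau_i$ all induce the same automorphism of $M_0/p^3M_0$, and this automorphism commutes with the action of $\Gamma$.*

Sections 4-7 are devoted to the following statement.

**Theorem 3.1** *There exist a non-empty finite set $T$ of admissible primes and a surjection $\rho:G_k\to\Gamma$ lifting $G_k\to\Delta$, unramified outside $T$ and $p$, such that the image of inertia at each prime of $T$ is generated by a conjugate of one of the $\tau_i$. The set $T$ can be taken disjoint from any given finite set.*

We send a generator of inertia at the $i$-th prime of $T$ to a conjugate of one of the $\tau_j$. The word $\lambda_i$ which represents Frobenius must then be sent to an element commuting with it. Chebotarev's theorem controls the part of $\lambda_i$ in which no prime is repeated and the $i$-th prime does not occur. We do not control the rest.

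We therefore prepare $N$ candidates for each prime of $T$. At each order, the controllable part has about $N$ times as many coefficients as the rest, so some choice of candidates solves the equations to the required precision.

The size of $T$ grows with this precision. In the linearized equations, all but $d$ of the primes of $T$ will be eliminated by means of their linking numbers. The remaining system is fixed in advance, and it alone determines the precision needed.

## 4. *Presentation of the Galois groups*

4.1. *Cohomology.*

**Lemma 4.1.1** *Let $E$ be a finite $p$-extension of $k'$, Galois over $k$, and let $A$ be a finite $\mathbf F_p[\mathrm{Gal}(E/k)]$-module. Then:*

*(i) $H^0(k,A')=0$, and the restriction $H^1(k,A')\to H^1(E(\mu_p),A')$ is injective;*

*(ii) $H^2(k_v,A)=0$ for $v\mid p\infty$.*

PROOF: The field $E$ is totally real. Hence $\mathrm{Gal}(E(\mu_p)/E)$ is a normal subgroup of $\mathrm{Gal}(E(\mu_p)/k)$, of order prime to $p$, with no non-zero fixed vector in $A'$. All the groups $H^i(\mathrm{Gal}(E(\mu_p)/k),A')$ therefore vanish, which gives (i).

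Over a completion of $k'$ above $p$, all composition factors of $A'$ are isomorphic to $\mu_p$. So $H^0(k_v,A')=0$ for $v\mid p$ by (H), and local duality applies. The infinite places contribute nothing since $p$ is odd. ∎

**Lemma 4.1.2** *There is a finite set $S_0$ of admissible primes such that, for every finite set $S\supset S_0$ of admissible primes and every simple $\mathbf F_p[\Delta]$-module $A$,*
$$H^2(G_{k,S},A)\xrightarrow{\ \sim\ }\bigoplus_{v\in S}H^2(k_v,A),\qquad \dim Z^1(\mathcal G_S,A)=(1+\sharp S)\dim A .$$

PROOF: By lemma 4.1.1 and Chebotarev's theorem, each non-zero class in the finite group $H^1(G_{k,\emptyset},A')$ is non-zero at some admissible prime. Let $S_0$ contain such a prime for each class and each simple $A$.

A class in $H^1(G_{k,S},A')$ which is locally trivial on $S$ is unramified there, hence zero. Poitou-Tate duality and lemma 4.1.1 now give the isomorphism. Each summand has dimension $\dim A$.

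Complex conjugations act trivially on $A$, so the Euler characteristic of $A$ is zero. Thus $\dim Z^1(G_{k,S},A)=\dim A+\dim H^2(G_{k,S},A)$. Finally, all these cocycles factor through $\mathcal G_S$. ∎

We fix $S_0$ from now on.

4.2. *Generators and relations.*

**Lemma 4.2.1** *There is a finitely generated $\Delta$-group $F_0$ with $\mathrm{cd}_pF_0\le1$, and a surjection $F_0\to\mathcal G_{S_0}$ of $\Delta$-groups, such that*
$$\dim Z^1(F_0,A)=(1+\sharp S_0)\dim A$$
*for every finite-dimensional representation $A$ of $F_0$ over $\mathbf F_p$ or $\mathbf Q_p$.*

PROOF: Recall that $\mathrm{cd}_p\le1$ means that homomorphisms from the group lift through every extension with pro-$p$ kernel ([Se] I.3.4). Map a free profinite group of finite rank onto $\mathcal G_{S_0}$, and replace the kernel of its map to $\Delta$ by its maximal pro-$p$-quotient. This gives a $\Delta$-group with the lifting property. Let $F_0$ be a minimal closed subgroup of it mapping onto $\mathcal G_{S_0}$. Then $F_0$ is finitely generated and $\mathrm{cd}_pF_0\le1$.

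Let $A$ be simple over $\mathbf F_p$, and let $z\in Z^1(F_0,A)$. If $z$ were non-zero on $\mathrm{Ker}(F_0\to\mathcal G_{S_0})$, it would map this kernel onto $A$. The zeros of $z$ would then form a proper closed subgroup mapping onto $\mathcal G_{S_0}$. So $Z^1(F_0,A)=Z^1(\mathcal G_{S_0},A)$.

By the lifting property, $Z^1(F_0,\cdot)$ is exact on finite $p$-primary modules. Hence $\sharp Z^1(F_0,A)=(\sharp A)^{1+\sharp S_0}$ for all such modules. The case of $\mathbf Q_p$ follows by passing to the limit over the quotients of a stable lattice. ∎

**Lemma 4.2.2** *Let $S\supset S_0$, and let $F\to\mathcal G_S$ be a surjection of $\Delta$-groups such that $\dim Z^1(F,A)=(1+\sharp S)\dim A$ for every simple $\mathbf F_p[\Delta]$-module $A$. For each $v\in S$ let $(s_v,t_v)$ be any lift to $F$ of a local pair. Then the elements $s_vt_vs_v^{-1}t_v^{-Nv}$ generate the kernel $R$ as a normal subgroup.*

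PROOF: Otherwise there is an $F$-equivariant surjection $f:R\to A$, with $A$ simple, which kills these elements. The group $F/\mathrm{Ker}f$ is an extension of $\mathcal G_S$ by $A$, and $G_{k_v}\to\mathcal G_S$ lifts to it for every $v\in S$.

By lemma 4.1.2 the map $G_{k,S}\to\mathcal G_S$ lifts as well. The lift has values in a $\Delta$-group, so it factors through $\mathcal G_S$, and the extension splits. This yields a cocycle of $F$ which is non-zero on $R$, contrary to $\dim Z^1(F,A)=\dim Z^1(\mathcal G_S,A)$. ∎

For $v\in S_0$ we fix a lift $(s_v,t_v)$ to $F_0$ of a local pair in $\mathcal G_{S_0}$.

## 5. *Choice of the auxiliary primes*

5.1. *The reduced group.* Let $Q$ be a finite quotient of $F_0$ through which $F_0\to\Delta$ factors, and let $X$ be a finite set. Let $\mathcal D$ be the abstract free product of $Q$ and of groups $\langle x_q\rangle$ of order $p$, for $q\in X$. Let $\Pi$ be the kernel of the projection $\mathcal D\to Q$, and let $K_q$ be the normal closure of $x_q$ in $\mathcal D$. Put
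$$\mathcal U=\prod_{q\in X}[K_q,K_q],\qquad \mathcal E=\mathcal D/\mathcal U .$$
The group $\Pi/\mathcal U$ is a product of finitely many abelian normal subgroups, hence nilpotent. It is generated by finitely many elements of order $p$. So $\mathcal E$ is a finite $\Delta$-group.

Let $F_X=F_0\sqcup\bigsqcup_{q\in X}\mathbf Z_p$, the new generators being again written $x_q$. There is an obvious surjection $\theta:F_X\to\mathcal E$.

**Proposition 5.1.1** *Let $e_v$ ($v\in S_0$) and $e_q$ ($q\in X$) be arbitrary elements of $\Pi$. One can identify $X$ with a set of admissible primes, disjoint from $S_0$ and from any given finite set, and find a surjection of $\Delta$-groups $F_X\to\mathcal G_{S_0\cup X}$ whose kernel is normally generated by elements*
$$s'_vt'_vs_v'^{-1}t_v'^{-Nv}\quad(v\in S_0),\qquad \lambda_qx_q\lambda_q^{-1}x_q^{-Nq}\quad(q\in X),$$
*where, in $\mathcal E$,*
$$\theta(t'_v)=e_v\,\theta(t_v),\qquad \theta(\lambda_q)\in e_qK_q .$$

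To prove this, let $\mathcal R$ be the normal subgroup of $\mathcal E$ generated by the desired relations
$$s_v(e_vt_v)s_v^{-1}(e_vt_v)^{-Nv}\quad(v\in S_0),\qquad e_qx_qe_q^{-1}x_q^{-1}\quad(q\in X).$$
We put $\mathcal M=\mathcal E/\mathcal R$, and keep the same letters for images in quotients.

5.2. *Realization of $\mathcal M$.*

**Lemma 5.2.1** *One can identify $X$ with a set of admissible primes as above, and find a surjection $\psi:\mathcal G_{S_0\cup X}\to\mathcal M$ such that:*

*(i) for $v\in S_0$, some local pair at $v$ maps to $(s_v,e_vt_v)$;*

*(ii) for $q\in X$, some local pair at $q$ maps into $e_qK_q\times\{x_q\}$;*

*(iii) modulo the $x_q$, the map $\psi$ factors through $\mathcal G_{S_0}$ and is induced by $F_0\to Q$.*

PROOF: Number the elements of $X$, and let $\mathcal M_j$ be the quotient of $\mathcal M$ obtained by killing the $x_l$ with $l>j$. By lemma 4.2.2, the map $F_0\to\mathcal M_0$ induces a surjection $\psi_0:\mathcal G_{S_0}\to\mathcal M_0$.

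Suppose that the first $j-1$ primes have been chosen, together with a surjection $\psi_{j-1}:G_k\to\mathcal M_{j-1}$ lifting $\psi_0$. Suppose that it satisfies (i) and (ii) in $\mathcal M_{j-1}$ and is unramified outside $p$, $S_0$ and these primes. Let $E$ be the field it cuts out. The kernel $A$ of $\mathcal M_j\to\mathcal M_{j-1}$ is elementary abelian. As a module it is generated by $x=x_j$, and $x$ is fixed by $e_j$.

*Local lifts.* At $S_0$ and at the primes already chosen, the relations of $\mathcal M$ provide local lifts $\psi_v$ to $\mathcal M_j$ satisfying (i) and (ii). For (ii), note that the image of $K_q$ is abelian and that $Nq\equiv1\bmod p$. At the other primes not above $p$ we choose unramified lifts $\psi_v$. Above $p$ and $\infty$, lifts exist by lemma 4.1.1.

*A global lift.* By the same lemma and Chebotarev's theorem, a class in $H^1(k,A')$ which is locally trivial everywhere is zero. By duality the same holds in $H^2(k,A)$. Hence $\psi_{j-1}$ has a lift $\psi':G_k\to\mathcal M_j$.

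Let $\Sigma$ be a finite set of places containing those above $p\infty$, the set $S_0$, the primes already chosen, and the primes ramified in $\psi'$. For $v\in\Sigma$ not above $p\infty$, write $\psi_v=c_v\,\psi'$ with $c_v\in Z^1(k_v,A)$. Put $c_v=0$ above $p\infty$. Let $\mathcal H$ be the finite group of classes in $H^1(k,A')$ unramified outside $\Sigma$, and define
$$\ell(\xi)=\sum_{v\in\Sigma}\langle c_v,\xi\rangle_v\qquad(\xi\in\mathcal H).$$

*The new prime.* Fix an identification of the groups $\mu_p$ and $\mathbf F_p$. The homomorphism
$$G_{E(\mu_p)}\longrightarrow\mathrm{Hom}(\mathcal H,\mathbf F_p),\qquad h\longmapsto\big(\xi\mapsto\xi(h)(x)\big)$$
is surjective. Indeed, suppose that $\xi(h)(x)=0$ for all $h$. Conjugating $h$ shows that $\xi(h)$ kills every conjugate of $x$. So $\xi$ vanishes on $G_{E(\mu_p)}$, and $\xi=0$ by lemma 4.1.1.

Since $E$ and $k'(\mu_p)$ are linearly disjoint over $k'$, there is $g\in G_{k'(\mu_p)}$ with $\psi_{j-1}(g)=e_j$. It fixes $x$ and $\mu_p$, so $\xi(g)(x)$ depends only on the class of $\xi$. After multiplying $g$ by a suitable $h$ we have
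$$\xi(g)(x)=-\ell(\xi)\qquad\text{for all }\xi\in\mathcal H .$$
Choose a prime $q\notin\Sigma$, outside the given finite set, whose Frobenius is $g$ in a finite Galois extension trivializing $\psi'$, $\mu_p$ and $\mathcal H$. It is admissible.

Let $\chi:G_{k_q}\to\mathbf F_p$ be a ramified character, and put $c_q=\chi\cdot x$. By local duality we may scale $\chi$ so that $\langle c_q,\xi\rangle_q=\xi(g)(x)$ for all $\xi\in\mathcal H$. The family $(c_v)_{v\in\Sigma\cup\{q\}}$ is then orthogonal to $\mathcal H$. The Poitou-Tate sequence gives a global cocycle $c$, unramified outside $\Sigma\cup\{q\}$, which is cohomologous to $c_v$ for $v\in\Sigma$ and differs from $c_q$ by an unramified class at $q$.

Put $\psi_j=c\,\psi'$. A suitable generator of inertia at $q$ maps to $x$, so $\psi_j$ is surjective. A Frobenius at $q$ maps into $e_jA$. At the primes of $\Sigma$ not above $p$, $\psi_j$ is conjugate to $\psi_v$, and it becomes equal to $\psi_v$ after changing the place above $v$. This completes the induction. ∎

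5.3. *Proof of proposition 5.1.1.* Put $S=S_0\cup X$. The kernel of $\mathcal G_S\to\mathcal G_{S_0}$ is normally generated by inertia at $X$, so $\psi$ maps it onto $\mathrm{Ker}(\mathcal M\to\mathcal M_0)$. Hence
$$\mathcal G_S\longrightarrow\mathcal M\times_{\mathcal M_0}\mathcal G_{S_0}$$
is surjective, with pro-$p$ kernel. We lift the natural map from $F_0$ to this fibre product to a map $F_0\to\mathcal G_S$. We send $x_q$ to the inertia element of the local pair in (ii).

This defines $\varpi:F_X\to\mathcal G_S$ with $\psi\varpi\equiv\theta\bmod\mathcal R$. The image of $\varpi$ maps onto $\mathcal G_{S_0}$ and contains normal generators of the pro-$p$ kernel of $\mathcal G_S\to\mathcal G_{S_0}$. By Frattini's argument $\varpi$ is surjective.

Lift the local pairs of lemma 5.2.1 to pairs $(s'_v,t'_v)$ and $(\lambda_q,x_q)$ in $F_X$. By lemmas 4.2.1 and 4.2.2, the corresponding relations normally generate $\mathrm{Ker}\,\varpi$, whatever lifts are taken. The required formulas for $\theta(t'_v)$ and $\theta(\lambda_q)$ hold modulo $\mathcal R$, as does $\theta(s'_v)=\theta(s_v)$. It is therefore enough to show that $\theta(\mathrm{Ker}\,\varpi)=\mathcal R$, since the lifts can then be adjusted.

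The inclusion $\theta(\mathrm{Ker}\,\varpi)\subset\mathcal R$ is clear. Let $O=\mathrm{Ker}(\mathcal E\to\Delta)$, a $p$-group containing $\mathcal R$. All the norms are $1$ modulo $p$. Changing the letters of a local relation by elements of $\mathcal R$ thus does not change it modulo $\mathcal R^p[\mathcal R,O]$. Hence $\mathcal R=\theta(\mathrm{Ker}\,\varpi)\,\mathcal R^p[\mathcal R,O]$, which forces equality. ∎

## 6. *Selection of the ramified primes*

This section is group theory only. Let $B\rtimes Q$ be a finite group, where $B$ is a $p$-group of class at most $\nu$, with $\nu\ge1$. Assume that $B$ is generated by the $Q$-conjugates of elements $y_1,\dots,y_d$ with $y_i^p=1$. Put
$$n=(2\nu+1)d,\qquad J=\{d+1,\dots,n\},$$
and define $y_i$ for $d<i\le n$ by $y_i=y_{i-d}$. The set $J$ has an even number of elements.

We take $X$ to be a disjoint union of sets $X_1,\dots,X_n$ with $N$ elements each. A *vertex* is an element $\mathbf q=(q_1,\dots,q_n)$ of $X_1\times\cdots\times X_n$. It defines a homomorphism $\beta_{\mathbf q}:\mathcal D\to B\rtimes Q$ which is the identity on $Q$, sends $x_{q_i}$ to $y_i$, and kills the other $x_q$. Constants implied by $O(\cdot)$ are independent of $N$.

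The group $\Pi^{ab}$ is the free $\mathbf F_p[Q]$-module on the $x_q$. We write $\sum_q(\partial_qw)\,x_q$ for the class of $w\in\Pi$.

6.1. *Size of the uncontrolled part.*

**Lemma 6.1.1** *For fixed $l\ge1$, the images of $\mathcal U$ and of $K_q$ in $\Pi/\gamma_{l+1}\Pi$ have order $\exp O(N^{l-1})$.*

PROOF: We work in $\Pi/\gamma_{l+1}\Pi$, whose exponent divides $p^l$. Consider iterated commutators, with any bracketing, in the generators $gx_qg^{-1}$, where $g\in Q$ and $q\in X$. Call $q$ the index of such a generator.

Let $\mathcal U_j$ be generated by the commutators of weight at least $j$ in which some index is repeated. Descending induction on $j$ shows that $\mathcal U_j$ is normal and that $\mathcal U_j/\mathcal U_{j+1}$ is central. This quotient has $O(N^{j-1})$ generators, so $\mathcal U_2$ has order $\exp O(N^{l-1})$.

The same argument applies to the commutators in which a given index $q$ occurs, and these generate the image of $K_q$. Any two of them commute modulo $\mathcal U_2$. Hence the image of $\mathcal U$ lies in $\mathcal U_2$. ∎

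6.2. *Existence of a good vertex.*

**Proposition 6.2.1** *Let $b_v$ ($v\in S_0$) and $b_1,\dots,b_n$ be elements of $B$. For $N$ large there exist $e_v,e_q\in\Pi$ with the following property. For every choice of $w_v\in e_v\mathcal U$ and $w_q\in e_q\mathcal UK_q$, there is a vertex $\mathbf q$ such that:*

*(i) $\beta_{\mathbf q}(w_v)=b_v$ for $v\in S_0$, and $\beta_{\mathbf q}(w_{q_i})=b_i$ for $1\le i\le n$;*

*(ii) the matrix $(\partial_{q_j}w_{q_i})_{i,j\in J}$ is invertible over $\mathbf F_p[Q]$.*

PROOF: Call a left-normed commutator in the generators $gx_qg^{-1}$ *transverse* if its indices lie in pairwise distinct sets $X_i$. We look for
$$e_v=e_v^{(1)}\cdots e_v^{(\nu+1)},\qquad e_q=e_q^{(1)}\cdots e_q^{(\nu)} .$$
Here $e_v^{(j)}$ is the product, in a fixed order, of all transverse commutators of weight $j$, raised to exponents in $\{0,\dots,p-1\}$. For $q\in X_i$, the element $e_q^{(j)}$ has the same form, using only commutators with no index in $X_i$. At stage $a$, for $1\le a\le\nu+1$, we choose the $e_v^{(a)}$ and, if $a\ge2$, the $e_q^{(a-1)}$.

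Write $w_v=e_vu_v$ and $w_q=e_qu_q$. A *state* at stage $a$ is the family of classes of the $u_v$ modulo $\gamma_{a+1}\Pi$ and of the $u_q$ modulo $\gamma_a\Pi$. There are $nN$ indices $q$, so lemma 6.1.1 shows that the number of states is $\exp O(N^{a-1})$.

Let $Z_a$ be the set of vertices which satisfy
$$\beta_{\mathbf q}(w_v)\equiv b_v \bmod\gamma_{a+1}B,\qquad \beta_{\mathbf q}(w_{q_i})\equiv b_i\bmod\gamma_aB$$
for all $v$ and $i$, and which also satisfy (ii) if $a\ge2$. It depends only on the state and on the choices made up to stage $a$. Let $Z_0$ be the set of all vertices. We show by induction that the choices can be made so that
$$\sharp Z_a\ge\delta_aN^n\quad\text{for every state,}$$
with $\delta_a>0$ independent of $N$. The case $a=\nu+1$ is the proposition.

Suppose that this has been done for $a-1$. Fix a state at stage $a$, and choose the exponents of stage $a$ independently and uniformly at random.

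*A given vertex $\mathbf q\in Z_{a-1}$ lies in $Z_a$ with probability at least $\eta=(\sharp B)^{-n-\sharp S_0}p^{-n^2\sharp Q}$.* Each of $y_1,\dots,y_d$ is repeated $2\nu+1$ times in $y_1,\dots,y_n$. For $j\le\nu$ and any $i$, the elementary abelian group $\gamma_jB/\gamma_{j+1}B$ is therefore spanned by the images under $\beta_{\mathbf q}$ of the transverse commutators of weight $j$ with no index in $X_i$. So the elements
$$\beta_{\mathbf q}(e_v^{(a)})\in\gamma_aB/\gamma_{a+1}B,\qquad \beta_{\mathbf q}(e_{q_i}^{(a-1)})\in\gamma_{a-1}B/\gamma_aB$$
are independent and uniformly distributed. This proves the claim for $a\ne2$.

For $a=2$, put $L_{ij}=\partial_{q_j}w_{q_i}$. The diagonal entries are determined by the state. The other entries are uniform in $\mathbf F_p[Q]$, and independent of each other and of the $e_v^{(2)}$. It suffices to find one set of values for them which satisfies (ii) and the equations $\sum_jL_{ij}y_j=b_i$ in $B^{ab}$.

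Divide $J$ into pairs, and make $(L_{ij})_{i,j\in J}$ block diagonal. On a pair whose diagonal entries are $f$ and $f'$, use the invertible block
$$\begin{pmatrix}f&1\\ f'f-1&f'\end{pmatrix}.$$
The $i$-th equation can then be solved with the columns $1,\dots,d$ if $i\in J$, and with the columns $d+1,\dots,2d$ if $i\le d$. The claim follows.

*Concentration.* The expectation of $\sharp Z_a$ is at least $\eta\delta_{a-1}N^n$. There are $O(N^a)$ random exponents. Each affects only the vertices with $a$ prescribed coordinates, so it changes $\sharp Z_a$ by at most $N^{n-a}$.

We use the bounded differences inequality [Mc]. If changing the $r$-th of a family of independent variables changes a function by at most $c_r$, then the function falls below its mean by $\epsilon$ or more with probability at most $\exp(-2\epsilon^2/\sum c_r^2)$.

With $\delta_a=\eta\delta_{a-1}/2$, the probability that $\sharp Z_a<\delta_aN^n$ is thus at most $\exp(-c'N^a)$, where $c'>0$ is independent of $N$ and of the state. There are only $\exp O(N^{a-1})$ states. For large $N$, some choice of the exponents therefore works for all of them. ∎

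## 7. *Construction of the representation*

We return to the situation of section 3. Multiplying $M_0$ by a power of $p$ preserves (C). We may therefore assume that $[M_0,M_0]\subset pM_0$ and that $\Gamma_0=\exp M_0$ is a uniform open normal subgroup of $\Gamma$ contained in $\Phi(P)$.

Put $\Gamma_r=\exp(p^rM_0)$. This group acts trivially on $M_0/p^rM_0$, and
$$\log(\exp u\,\exp u')\equiv u+u'\bmod p^{r+r'}M_0\qquad(u\in p^rM_0,\ u'\in p^{r'}M_0).$$
We give $M$ the norm with unit ball $M_0$, and use the supremum norm on direct sums and on cocycles.

The operator
$$\pi_i=1-\frac1p\sum_{r=0}^{p-1}\tau_i^r$$
is a projector of $M$, of norm at most $p$, with kernel $M^{\tau_i}$. On $\pi_iM$ the operator $1-\tau_i$ has the inverse $-\frac1p\sum_{r=0}^{p-1}r\tau_i^r$, of norm at most $p$. The values at $\tau_i$ of the cocycles of $\langle\tau_i\rangle$ are exactly the elements of $\pi_iM$.

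7.1. *Choice of the model relations.* For $r\ge1$ let
$$F(r)=F_0\sqcup\langle y_1\rangle\sqcup\cdots\sqcup\langle y_r\rangle,$$
with each $y_i$ of order $p$. Lift $F_0\to\Delta$ to $\Gamma$, and extend the lift to $\varphi_0:F(d)\to\Gamma$ by $y_i\mapsto\tau_i$. By Frattini's argument $\varphi_0$ is surjective.

Let $\mathcal B$ be the kernel of the retraction $F(d)\to F_0$ which kills the $y_i$. Then $\varphi_0(\mathcal B)=P$. Put $R_1=\mathcal B\cap\mathrm{Ker}\,\varphi_0$.

**Lemma 7.1.1** *There exist $r_v\in\mathcal Bt_v\cap\mathrm{Ker}\,\varphi_0$ for $v\in S_0$, and $r_1,\dots,r_d\in R_1$, such that the map*
$$\Theta:Z^1(F(d),M)\longrightarrow M^{S_0}\oplus\bigoplus_{i=1}^d\pi_iM,\qquad z\longmapsto\big((z(r_v))_v,(\pi_iz(r_i))_i\big)$$
*is surjective.*

PROOF: The $\Gamma$-module $M$ is semisimple. Let $V$ run through its simple constituents up to isomorphism, and put $D_V=\mathrm{End}_\Gamma(V)$ and $Z_V=H^1(F(d),V)$. We have $V^P=0$, since $M$ has trivial centre. We also have $H^1(P,V)=0$, by Lazard's comparison with Lie algebra cohomology ([La] V.2.4.10) and Whitehead's lemma. Lemma 4.2.1 gives
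$$\dim Z_V=\sharp S_0\cdot\dim V+\sum_{i=1}^d\dim\pi_iV. \tag{1}$$

A class $z\in Z_V$ which vanishes on $R_1$ is zero. Indeed, its restriction to $\mathcal B$ factors through $P$, so after subtracting a coboundary it vanishes on $\mathcal B$. As $\mathcal B$ is normal, $z$ then takes its values in $V^P=0$.

Put $H=\bigoplus_V\mathrm{Hom}_{D_V}(Z_V,V)$, with $\Gamma$ acting through the targets. Evaluation of cocycles is a continuous $F(d)$-equivariant homomorphism $\mathrm{ev}:\mathrm{Ker}\,\varphi_0\to H$. The module $H$ is semisimple, and every $\Gamma$-map $H\to V$ is evaluation at an element of $Z_V$. By the previous paragraph $\mathrm{ev}(R_1)$ spans $H$. Being a closed subgroup, it is open.

By (1), there are elements $h_v,h_i\in H$ such that each of the maps
$$Z_V\longrightarrow V^{S_0}\oplus\bigoplus_i\pi_iV,\qquad z\longmapsto\big((h_v(z)),(\pi_ih_i(z))\big)$$
is bijective. The families with this property form a non-empty Zariski open set, which meets every coset of an open subgroup. Finally $\mathcal Bt_v\cap\mathrm{Ker}\,\varphi_0$ is a coset of $R_1$, because $\varphi_0(t_v)\in P$. So we can take $h_v=\mathrm{ev}(r_v)$ and $h_i=\mathrm{ev}(r_i)$. ∎

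Choose $b_0\ge0$ such that each $w$ has a preimage under $\Theta$ of norm at most $p^{b_0}\|w\|$. We set
$$b=b_0+2,\qquad m=b+3,\qquad c=2b+5 .$$
These integers are fixed before any auxiliary prime is chosen.

7.2. *The approximate solution.* Choose an open normal subgroup $\mathcal N$ of $F(d)$ such that
$$\varphi_0(\mathcal N)\subset\Gamma_c,\qquad z(\mathcal N)\subset p^cM_0\quad\text{for all }z\in Z^1(F(d),M_0).$$
This is possible because $Z^1(F(d),M_0)$ is finitely generated. Intersecting $\mathcal N$ with its inverse image under the retraction onto $F_0$, we may assume that it is stable under that retraction. Then $F(d)/\mathcal N=B\rtimes Q$, where $B$ and $Q$ are the images of $\mathcal B$ and $F_0$.

We apply proposition 6.2.1 to this group, taking
$$b_v=r_vt_v^{-1}\quad(v\in S_0),\qquad b_i=r_i\quad(i\le d),\qquad b_i=1\quad(i\in J).$$
We then apply proposition 5.1.1 to the resulting $X$, $e_v$ and $e_q$. This gives a set of primes $X$ and words $t'_v,\lambda_q\in F_X$.

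For a vertex $\mathbf q$, let $\alpha_{\mathbf q}:F_X\to F(n)$ be the identity on $F_0$, send $x_{q_i}$ to $y_i$, and kill the other $x_q$. Let $\kappa:F(n)\to F(d)$ be the identity on $F_0$ and reduce the indices of the $y_i$ modulo $d$.

The map $\theta$ and all the maps $\kappa\alpha_{\mathbf q}\bmod\mathcal N$ define a homomorphism from $F_X$ to a finite product of groups. Its image is that of $\mathcal D$ under the projection to $\mathcal E$ and the $\beta_{\mathbf q}$. We may thus represent $t'_vt_v^{-1}$ and $\lambda_q$, for all these maps at once, by elements $w_v\in e_v\mathcal U$ and $w_q\in e_q\mathcal UK_q$.

Fix a vertex $\mathbf q$ given by proposition 6.2.1 for these elements, and put
$$W_v=\alpha_{\mathbf q}(t'_v),\qquad \Lambda_i=\alpha_{\mathbf q}(\lambda_{q_i}).$$
Modulo $\mathcal N$ we have
$$\kappa(W_v)\equiv r_v,\qquad \kappa(\Lambda_i)\equiv r_i\quad(i\le d),\qquad \kappa(\Lambda_i)\equiv1\quad(i\in J). \tag{2}$$
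In particular $\varphi_*=\varphi_0\kappa:F(n)\to\Gamma$ sends all the $W_v$ and $\Lambda_i$ into $\Gamma_c$. We extend the notations $\tau_i$ and $\pi_i$ periodically to $i\le n$.

7.3. *Inversion of the Fox matrix.* Let $F(n)$ act on $M$ through $\varphi_*$, and define
$$D:Z^1(F(n),M)\longrightarrow M^{S_0}\oplus\bigoplus_{i=1}^n\pi_iM,\qquad z\longmapsto\big((z(W_v))_v,(\pi_iz(\Lambda_i))_i\big).$$

**Proposition 7.3.1** *Every $w$ in the target of $D$ has a preimage of norm at most $p^b\|w\|$.*

PROOF: Write $D=(D',D'')$, where $D''$ consists of the components indexed by $J$. We examine $D$ on two kinds of cocycles.

First let $z_0\in Z^1(F(d),M)$. By (2) and the choice of $\mathcal N$,
$$\|D(z_0\circ\kappa)-(\Theta z_0,0)\|\le p^{1-c}\|z_0\|. \tag{3}$$

Next let $u=(u_j)\in\bigoplus_{j\in J}\pi_jM$. Let $z_u$ be the cocycle which vanishes on $F_0$ and on $y_1,\dots,y_d$, and which sends $y_j$ to $u_j$ for $j\in J$. Its norm is $\|u\|$, and
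$$z_u(\Lambda_i)=\sum_{j\in J}a_{ij}u_j .$$
Here $a_{ij}\in\mathbf Z_p[[\Gamma]]$ is the Fox derivative of $\lambda_{q_i}$ with respect to $x_{q_j}$. That is, it is the value at $\lambda_{q_i}$ of the cocycle $F_X\to\mathbf Z_p[[\Gamma]]$, for the action through $\varphi_*\alpha_{\mathbf q}$, which is $1$ on $x_{q_j}$ and $0$ on the other factors.

The image of $a_{ij}$ in $\mathbf F_p[\Delta]$ is that of $\partial_{q_j}w_{q_i}$. The kernel of $\mathbf Z_p[[\Gamma]]\to\mathbf F_p[\Delta]$ lies in the Jacobson radical. By proposition 6.2.1 (ii), the matrix $a=(a_{ij})_{i,j\in J}$ is therefore an automorphism of $M_0^J$.

Let $\pi$ be the diagonal operator $(\pi_j)_{j\in J}$. By (C), the integral operator $p\pi$ commutes with $a$ modulo $p^3$, so that $\|a\pi-\pi a\|\le p^{-2}$. If $w''=\pi w''$, then
$$\pi a\,(\pi a^{-1}w'')=w''+\pi(a\pi-\pi a)a^{-1}w'',$$
and the last term has norm at most $p^{-1}\|w''\|$. Hence $u\mapsto D''z_u=\pi au$ is bijective on $\bigoplus_{j\in J}\pi_jM$, and its inverse has norm at most $p$.

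Now let $w=(w',w'')$. Choose $u$ with $D''z_u=w''$. Then $\|z_u\|\le p\|w\|$ and $\|D'z_u\|\le p^2\|w\|$. Choose $z_0$ with
$$\Theta z_0=w'-D'z_u,\qquad \|z_0\|\le p^b\|w\| .$$
By (3), the cocycle $z=z_u+z_0\circ\kappa$ satisfies
$$\|z\|\le p^b\|w\|,\qquad \|Dz-w\|\le p^{b+1-c}\|w\|\le p^{-1}\|w\| .$$
We repeat this with the remainder and sum the resulting series. ∎

7.4. *Proof of theorem 3.1.* Consider a homomorphism $\varphi:F(n)\to\Gamma$ and elements $g_1,\dots,g_n\in\Gamma_m$ such that
$$\varphi\equiv\varphi_*\bmod\Gamma_m,\qquad \varphi(y_i)=g_i\tau_ig_i^{-1}.$$
The elements $\varphi(W_v)$ and $\varphi(\Lambda_i)$ lie in $\Gamma_m$. We define the *error* of these data, an element of the target of $D$, by
$$\varepsilon=\Big(\big(\log\varphi(W_v)\big)_v,\ \big(\pi_i\,\mathrm{Ad}(g_i)^{-1}\log\varphi(\Lambda_i)\big)_i\Big).$$
For $\varphi=\varphi_*$ and $g_i=1$ we have $\|\varepsilon\|\le p^{1-c}$.

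*The inductive step.* Suppose that $\|\varepsilon\|\le p^{-l}$ with $l\ge c-1$. Put $r=l-b-1$, so that $r\ge m$. By proposition 7.3.1 there is a cocycle $z$ with values in $p^{r+1}M_0$ such that $Dz=-\varepsilon$. Write $z(y_i)=(1-\tau_i)u_i$ with $u_i\in p^rM_0$.

The logarithm identifies $\Gamma_r/\Gamma_{r+m}$ with $p^rM_0/p^{r+m}M_0$, on which $\varphi$ and $\varphi_*$ define the same action. Hence $\exp(z)\varphi$ is a homomorphism modulo $\Gamma_{r+m}$.

We define $\varphi'$ on $F_0$ by lifting this homomorphism to $\Gamma$, which is possible as $\mathrm{cd}_pF_0\le1$. We put $g'_i=\exp(u_i)g_i$ and $\varphi'(y_i)=g'_i\tau_ig_i'^{-1}$. Then $\varphi'\equiv\exp(z)\varphi$ modulo $\Gamma_{r+m}$ on each factor of $F(n)$, hence everywhere. Modulo $p^{r+m}M_0$ we obtain
$$\log\varphi'(W_v)\equiv\log\varphi(W_v)+z(W_v),$$
$$\mathrm{Ad}(g'_i)^{-1}\log\varphi'(\Lambda_i)\equiv\mathrm{Ad}(g_i)^{-1}\log\varphi(\Lambda_i)+z(\Lambda_i).$$
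Applying $\pi_i$ costs at most one factor $p$. The new error therefore has norm at most $p^{1-r-m}=p^{-l-1}$.

*The limit.* The step changes $\varphi$ and the $g_i$ only by elements of $\Gamma_{l-b-1}$. The process thus converges to data $(\varphi,g_i)$ with error zero. Then $\varphi(W_v)=1$. Moreover $\mathrm{Ad}(g_i)^{-1}\log\varphi(\Lambda_i)$ is fixed by $\tau_i$, so $\varphi(\Lambda_i)$ commutes with $\varphi(y_i)$.

It follows that $\varphi\alpha_{\mathbf q}:F_X\to\Gamma$ kills all the relations of proposition 5.1.1:

- at $v\in S_0$, because $t'_v$ maps to $1$;
- at $q\in X-\{q_1,\dots,q_n\}$, because $x_q$ maps to $1$;
- at $q_i$, because the image of $x_{q_i}$ has order $p$ and commutes with that of $\lambda_{q_i}$, while $Nq_i\equiv1\bmod p$.

So it defines a morphism $\rho:\mathcal G_{S_0\cup X}\to\Gamma$ of $\Delta$-groups. By subsection 5.3, the $t'_v$ and the $x_q$ lift generators of inertia. Hence $\rho$ has the required ramification, with $T=\{q_1,\dots,q_n\}$. It is surjective because $\varphi_*$ is surjective and $\Gamma_m\subset\Phi(P)$. ∎

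## 8. *Extensions unramified outside $p$*

8.1. *Lifting after a cyclic base change.* Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra $\mathfrak g$, possibly zero. Let $\mathfrak g_0$ be a $G$-stable lattice in $\mathfrak g$. Let $U$ be an open normal pro-$p$-subgroup of $G$ acting trivially on $\mathfrak g_0/p^3\mathfrak g_0$; such subgroups form a basis of neighbourhoods of $1$.

**Theorem 8.1.1** *There is an open normal subgroup $V\subset U$ of $G$ with the following property. Let $\bar\rho:G_k\to G/V$ be a surjection cutting out an extension $k'/k$ which satisfies (H). Then, for infinitely many cyclic extensions $K/k$ of degree $p$, there is a surjection $\rho_K:G_K\to G$ which is unramified outside $p$, trivial on complex conjugations, and congruent to $\bar\rho$ modulo $U$.*

*If $G=U$, the same conclusion holds for $k=\mathbf Q$ without any $\bar\rho$ being given.*

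PROOF: Let $\Omega=\mathbf Z/p\mathbf Z$, and let $\sigma$ act on $G^\Omega$ by cyclic shift. Let $P$ be the normal closure of $\sigma$ in $U^\Omega\rtimes\langle\sigma\rangle$.

For $u,u'\in U$, the group $P$ contains $(u,u^{-1},1,1,\dots)$ and $(u',1,u'^{-1},1,\dots)$. Since $p\ge3$, taking commutators shows that $P\supset[U,U]^\Omega$. The subgroup $[U,U]$ is open because $\mathfrak g$ is perfect. So $P$ is open, with Lie algebra $\mathfrak g^\Omega$, and the first projection maps $P\cap G^\Omega$ onto $U$. As $P$ is a finitely generated pro-$p$-group, it is generated by finitely many $U^\Omega$-conjugates $\tau_1,\dots,\tau_d$ of $\sigma$.

The diagonal copy of $G$ normalizes $P$. Put $\Gamma=GP$ and $V=G\cap P$, so that $\Gamma/P=G/V$. Modulo $p^3$, each $\tau_i$ acts on $\mathfrak g_0^\Omega$ as $\sigma$, and $\sigma$ commutes with the diagonal action of $G$. Thus (C) holds, and theorem 3.1 gives a surjection $\rho:G_k\to\Gamma$ lifting $\bar\rho$.

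Let $K$ be the fixed field of $\rho^{-1}(G^\Omega)$. It is cyclic of degree $p$ over $k$. At a prime of $T$, the image of inertia has order $p$ and meets $G^\Omega$ trivially. So $K/k$ is ramified at $T$, and the restriction of $\rho$ to $G_K$ is unramified outside $p$. Varying $T$ gives infinitely many fields $K$.

Let $\rho_K$ be the first coordinate of this restriction. It is surjective, since $\Gamma\cap G^\Omega$ contains the diagonal. It agrees with $\bar\rho$ modulo $U$, since $P\cap G^\Omega\subset U^\Omega$. Complex conjugations map into the pro-$p$-group $P$, hence to $1$.

If $G=U$, we apply the same argument with $\Gamma=P$ and $k=k'=\mathbf Q$. Surjectivity then follows from the fact that $P\cap G^\Omega$ projects onto $U$. ∎

8.2. *The main result.*

**Theorem 8.2.1** *Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra $\mathfrak g$. For infinitely many number fields $K$, the group $G$ is the Galois group of a totally real extension of $K$ unramified outside $p$. If $G$ is a pro-$p$-group, one can take $[K:\mathbf Q]=p^2$. If moreover $G$ acts trivially on $\mathfrak g_0/p^3\mathfrak g_0$ for some stable lattice $\mathfrak g_0$, one can take $K$ cyclic of degree $p$ over $\mathbf Q$.*

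PROOF: The last assertion is the case $G=U$ of theorem 8.1.1. For the others, choose $U$ and $V$ as in that theorem and put $\Delta=G/V$. We need an extension $k'/k$ with group $\Delta$ which satisfies (H).

If $G$ is a pro-$p$-group, we apply the last assertion to the finite $p$-group $\Delta$, whose Lie algebra is zero. This gives a totally real $\Delta$-extension $k'/k$, unramified outside $p$, with $k$ cyclic of degree $p$. The completions of $k'$ above $p$ have $p$-power degree over $\mathbf Q_p$, so they do not contain $\mu_p$. Theorem 8.1.1 then yields fields $K$ of degree $p^2$.

In general, embed $\Delta$ in a symmetric group $S_r$. By weak approximation there is a totally real $S_r$-extension $E/\mathbf Q$ unramified at $p$. Put $k_1=E^\Delta$. By weak approximation and Krasner's lemma there is an extension $k/k_1$ of degree $\sharp\Delta$ such that:

- the places above $p$ and $\infty$ split completely;
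- at each prime $v$ ramified in $E/k_1$, the algebra $k\otimes_{k_1}k_{1,v}$ is a product of copies of a completion of $E$ above $v$;
- some further prime, unramified in $E/k_1$, is totally ramified.

The last condition makes $k$ and $E$ linearly disjoint over $k_1$. The extension $k'=kE$ of $k$ then has group $\Delta$ and satisfies (H). ∎

8.3. *Lie algebras and examples.*

**Corollary 8.3.1** *Let $\mathfrak r$ be a reductive Lie algebra over $\mathbf Q_p$.*

*(i) If the centre of $\mathfrak r$ has dimension at most one, then $\mathfrak r$ is the Lie algebra of a totally real pro-$p$-extension, unramified outside $p$, of infinitely many cyclic fields of degree $p$.*

*(ii) If Leopoldt's conjecture holds at $p$ for totally real fields, no other reductive Lie algebra comes from a totally real extension of a number field, whatever the ramification.*

PROOF: Apply theorem 8.2.1 to a small uniform group with Lie algebra $[\mathfrak r,\mathfrak r]$. The extension obtained meets the cyclotomic $\mathbf Z_p$-extension in a finite extension, so their compositum has Lie algebra $[\mathfrak r,\mathfrak r]\oplus\mathbf Q_p$. This proves (i). If the centre has dimension at least two, some totally real number field has a $\mathbf Z_p^2$-extension, contrary to Leopoldt's conjecture. ∎

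The representation $\rho:G_{\mathbf Q}\to P$ in the proof of theorem 8.1.1 also gives a statement over $\mathbf Q$.

**Corollary 8.3.2** *For every semisimple Lie algebra $\mathfrak g$ over $\mathbf Q_p$, there is a totally real, finitely ramified pro-$p$-extension of $\mathbf Q$ with Lie algebra $\mathfrak g^{\oplus p}$, whose inertia groups away from $p$ have order at most $p$.*

**Split groups.** For every $r\ge2$, the groups $\mathrm{SL}_r(\mathbf Z_p)$ and $\mathrm{Sp}_{2r}(\mathbf Z_p)$ are Galois groups of totally real extensions unramified outside $p$. Their Sylow pro-$p$-subgroups occur over fields of degree $p^2$. Their principal congruence subgroups of level $p^3$ occur over cyclic fields of degree $p$. Twisting by a character of the cyclotomic $\mathbf Z_p$-extension gives, over these cyclic fields, totally even representations with open image in $\mathrm{GL}_r(\mathbf Z_p)$, unramified outside $p$.

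**Division algebras.** Let $\mathbf D$ be a central division algebra over a finite extension of $\mathbf Q_p$. Theorem 8.2.1 applies to the group of elements of reduced norm one in $\mathbf D$ and to all its open subgroups. These groups contain no non-trivial unipotent element.

**Remark 8.3.3** Some base change is needed in theorem 8.2.1: the maximal pro-$p$-extension of $\mathbf Q$ unramified outside $p$ is the cyclotomic $\mathbf Z_p$-extension. We do not claim that the degrees $p$ and $p^2$ are the smallest possible.
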